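# COUNTING NILPOTENT EXTENSIONS WITH PRESCRIBED RAMIFIED PRIMES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. A heuristic of Boston and Ellenberg predicts how many extensions of $\mathbb Q$ have, on average, a given Galois group, given ramified primes and given inertia classes. We prove this prediction for every nilpotent group of odd order and class $c$, provided that the inertia classes still generate the group when any $c-1$ of them are omitted. The error term saves a power, and the primes may range over arbitrary sets. The main tool is a large sieve inequality for arithmetic Milnor invariants of any length.

## 1. INTRODUCTION

Let $G\neq1$ be a finite nilpotent group of odd order and class $c$. We ask how many $G$-extensions of $\mathbb Q$ ramify at a given set of primes. For each prime $p\nmid|G|$, fix an element $\tau_p$ of the absolute Galois group $\Gamma_{\mathbb Q}$ which generates tame inertia at $p$. Given conjugacy classes $\mathbf C=(C_1,\dots,C_r)$ generating $G$ and distinct primes $\mathbf p=(p_1,\dots,p_r)$, put

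$$N(\mathbf p,\mathbf C):=\bigl|\{\varphi:\Gamma_{\mathbb Q}\to G\mid \varphi\text{ unramified outside }\mathbf p,\ \varphi(\tau_{p_i})\in C_i\text{ for all }i\}\bigr|.$$

All these homomorphisms are surjective. Call $p\nmid |G|$ *admissible* for a class $C$ if $C^p=C$. Then $N(\mathbf p,\mathbf C)=0$ unless each $p_i$ is admissible for $C_i$. For abelian $G$, class field theory gives $N(\mathbf p,\mathbf C)=1$ for all admissible $\mathbf p$. In general this is expected to hold on average.

**Conjecture 1.1.** (after [4], Section 4.3) *The mean of $N(\mathbf p,\mathbf C)$ over the admissible $\mathbf p\in[X,2X]^r$ tends to $1$ as $X\to\infty$.*

Boston and Ellenberg derive this value for $\ell$-groups from a model of random braids, subject to a transitivity hypothesis. It is also the value suggested by Bhargava's local masses [3].

Our main result, Theorem 5.3, proves Conjecture 1.1 under either of the following conditions:

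- **(I)** the classes still generate $G$ after any $c-1$ or fewer of them are omitted;
- **(II)** the elements of each $C_i$ commute with one another.

More precisely, for *arbitrary* sets $P_i\subseteq[1,X]$ of admissible primes we obtain

$$\sum_{\mathbf p\in P_1\times\dots\times P_r}N(\mathbf p,\mathbf C)=|P_1|\cdots|P_r|+O(X^{r-\delta})\qquad\text{with }\delta>0.$$

Condition (I) places no restriction on $G$. It holds for all but an exponentially small proportion of the $r$-tuples of classes. We also show that the completions at the ramified primes are independent and follow Bhargava's masses (Theorem 5.4), and we count extensions with $r$ ramified primes by the product of those primes (Corollary 6.1). Finally, for every $r$ we find the distribution of the largest quotient of the tame pro-$\ell$ Galois group in which each inertia group commutes with its conjugates (Corollary 7.1).

Klüners and Malle [10] determined the growth exponent of nilpotent Galois extensions ordered by discriminant. Their upper bound was extended to all permutation representations by Alberts [1]. Asymptotic formulas for various nilpotent groups are due to Koymans and Pagano [13], Fouvry and Koymans [6], and Alberts and Bucur [2], among others. The lower bound in [10], like these main terms, comes from inertia groups lying in abelian normal subgroups. For general inertia groups one must know how often a whole tower of central embedding problems is solvable.

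That question is governed by the arithmetic Milnor invariants of Morishita [18]. Theorem 4.1 gives power-saving cancellation for them in every length. Its closest predecessor is the trilinear large sieve for Rédei symbols of Koymans and Smith [14]. The idea that an alternating sum over a cube of primes becomes a Frobenius symbol is due to Smith [20]; see [12] for odd primes. We also use Koch's presentation [11], which underlies the parametrization in [13] as well, and the algebra from Milnor's work on link homotopy [17].

We do not prove all of Conjecture 1.1. With very few ramified primes, invariants with repeated indices become decisive. These are higher analogues of the spin symbols of [7], and our method does not control them. We also treat only the base field $\mathbb Q$. The restriction to odd order is necessary for the statement (Example 7.4).

## 2. NOTATION AND AUXILIARY RESULTS

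Fix an odd integer $n>1$ and a faithful character $e$ of $\mathbb Z/n$. We write $[a,b]=a^{-1}b^{-1}ab$ in groups and $[a,b]=ab-ba$ in rings. Longer commutators are left-normed, and $G=G_1\supseteq G_2\supseteq\cdots$ is the lower central series. For a word $w=w_1\cdots w_m$ we abbreviate $T_w=T_{w_1}\cdots T_{w_m}$ and $[T_w]=[T_{w_1},\dots,T_{w_m}]$.

For each prime $p\nmid n$ fix an embedding $\iota_p:\bar{\mathbb Q}\to\bar{\mathbb Q}_p$. In the corresponding decomposition group fix an inertia element $\tau_p$ generating tame inertia, and a Frobenius element $\sigma_p$.

Let $S$ be a finite set of primes not dividing $n$. Let $\mathcal G_S(\ell)$ be the Galois group of the maximal pro-$\ell$ extension of $\mathbb Q$ unramified outside $S$, and put $\mathcal G_S=\prod_{\ell\mid n}\mathcal G_S(\ell)$. Let $F$ be the product over $\ell\mid n$ of the free pro-$\ell$ groups on letters $x_p$, $p\in S$. The map $F\to\mathcal G_S$, $x_p\mapsto\tau_p$, is onto, because $\mathbb Q$ has no unramified extensions and $\mathcal G_S$ is pronilpotent. Choose preimages $y_p\in F$ of the $\sigma_p$.

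**Lemma 2.1.** (Koch) *A continuous homomorphism $\lambda$ from $F$ onto a finite group $H$ factors through $\mathcal G_S$ if and only if $\lambda(y_px_py_p^{-1})=\lambda(x_p)^p$ for all $p\in S$.*

*Proof.* The condition is the defining relation of the tame local Galois group, so it is necessary.

Conversely, let $Z\le H$ be central of prime order. By induction, $\lambda$ induces $\bar\varphi:\mathcal G_S\to H/Z$. At $p\in S$ the assignment $(\tau_p,\sigma_p)\mapsto(\lambda(x_p),\lambda(y_p))$ lifts $\bar\varphi$ locally. At the other primes there are unramified lifts.

A locally solvable central embedding problem over $\mathbb Q$ with kernel of prime order has a solution which agrees on all inertia groups with given local solutions, if almost all of these are unramified ([19], Section 2.1). Such a solution factors through $\mathcal G_S$ and maps $\tau_p$ to $\lambda(x_p)$. □

The Magnus expansion $x_p\mapsto1+U_p$ embeds $F$ into the non-commutative power series over $\prod_{\ell\mid n}\mathbb Z_\ell$. The *Milnor invariant* $\mu(q_1,\dots,q_m;p)$ is the coefficient of $U_{q_1}\cdots U_{q_m}$ in $y_p$. It depends on $S$ and on our choices, but none of our implied constants do.

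We use two standard facts ([16], Chapter 5), which carry over to pro-$\ell$ completions.

**Lemma 2.2.** (a) *An element of $F$ lies in $F_m$ if and only if its expansion has no terms of degree $1,\dots,m-1$. Taking the term of degree $m$ identifies $F_m/F_{m+1}$ with the Lie polynomials of degree $m$, and turns commutators into brackets.*

(b) *Let $J$ be a finite set and $i\in J$. The multilinear Lie polynomials in the $T_j$, $j\in J$, have as a basis the $[T_w]$, where $w$ runs over the orderings of $J$ starting with $i$. The only word starting with $i$ that occurs in such a $[T_w]$ is $T_w$, and it has coefficient $1$.*

Let $B_1\times\dots\times B_s$ be a product of finite sets, and write $\mathbb E$ for averages. A *weight* is a product $h_1\cdots h_s$ with $|h_j|\le1$ and $h_j$ independent of the $j$th coordinate. A *colouring* is a map with $O(1)$ values which is independent of some coordinate. By splitting according to their values, any bounded function of $O(1)$ colourings is a combination of $O(1)$ weights with bounded coefficients.

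The next inequality follows from $s$ applications of Cauchy–Schwarz ([8], Appendix B). In it, $\mathcal C$ denotes complex conjugation and $b^\omega=(b_j^{\omega_j})_j$.

**Lemma 2.3.** *For every function $\Phi$ and every weight $h$,*

$$\bigl|\mathbb E_b\,\Phi(b)h(b)\bigr|^{2^s}\le\mathbb E_{b^0,b^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\Phi(b^\omega).$$

Our only analytic input is a large sieve of a familiar kind; compare [5] and [15].

**Lemma 2.4.** *Fix a number field $E$ and $D\ge1$. Let $X\geq3$, and let $x$ run over a set of at most $R$ elements. For each $x$ suppose given*

- *an open normal subgroup $N_x\le\Gamma_E$ and a character $\Theta_x$ of $N_x$;*
- *a Galois field $L_x\supseteq E$ of degree at most $D$ and discriminant at most $X^D$ in absolute value, with $\Gamma_{L_x}\le\ker\Theta_x$;*
- *an element $\gamma_x\in N_x$ with $\Theta_x(\gamma_x)\ne1$.*

*Assume that, for each $x'$, the element $\gamma_x$ acts trivially on $L_{x'}$ for all but at most $\beta R$ indices $x$. Let $\lambda_x(\mathfrak q)$ be the value of $\operatorname{Ind}_{N_x}^{\Gamma_E}\Theta_x$ at the Frobenius of $\mathfrak q$, or $0$ if $\mathfrak q$ ramifies in $L_x$. Then for $|b_{\mathfrak q}|\le1$ we have*

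$$\sum_x\Bigl|\sum_{\mathcal N\mathfrak q\le X}b_{\mathfrak q}\lambda_x(\mathfrak q)\Bigr|\ll RX(\log X)^{O(1)}(\beta+X^{-1})^{\delta},$$

*where $\mathfrak q$ runs over primes of $E$, and $\delta>0$ and the constants depend only on $E$ and $D$.*

*Proof.* Denote the inner sum by $B_x$, and extend $\lambda_x$ multiplicatively to squarefree ideals. For fixed $k$ we have

$$B_x^k=\sum_{\mathcal N\mathfrak n\le X^k}b_{\mathfrak n}\lambda_x(\mathfrak n)+O(X^{k-1}),$$

with $\mathfrak n$ squarefree and $|b_{\mathfrak n}|\le k!$. Write $|B_x|^k=\varepsilon_xB_x^k$, sum over $x$, and apply Cauchy–Schwarz in $\mathfrak n$. This gives

$$\sum_x|B_x|^k\ll RX^{k-1}+X^{k/2}\Bigl(\sum_{x,x'}|W_{x,x'}|\Bigr)^{1/2},\qquad W_{x,x'}=\sum_{\mathfrak n}\lambda_x(\mathfrak n)\overline{\lambda_{x'}(\mathfrak n)}\exp(-\mathcal N\mathfrak n/X^k).$$

The divisor bound gives $W_{x,x'}\ll X^k(\log X)^{O(1)}$ for every pair.

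Suppose that $\gamma_x$ is trivial on $L_{x'}$. By Mackey's formula, $\operatorname{Ind}\Theta_x\otimes\operatorname{Ind}\bar\Theta_{x'}$ is a sum of representations induced from characters $\Theta_x\bar\Theta_{x'}^{\,t}$ of $N_x\cap N_{x'}$. Each of these characters is non-trivial at $\gamma_x$. So the Artin $L$-function of the tensor product is a product of entire Hecke $L$-functions of conductor $X^{O(1)}$.

The Dirichlet series of $\lambda_x\bar\lambda_{x'}$ equals this $L$-function times an Euler product which is holomorphic and $\ll X^{O(1)}$ for $\operatorname{Re}s\ge3/4$. Mellin inversion and the convexity bound ([9], Chapter 5) yield $W_{x,x'}\ll X^{3k/4+C}$, with $C$ independent of $k$. Taking $k\ge4C+4$ we get

$$\sum_x|B_x|^k\ll RX^k(\log X)^{O(1)}(\beta+X^{-1})^{1/2}.$$

Hölder's inequality finishes the proof. □

## 3. MILNOR INVARIANTS AS FROBENIUS SYMBOLS

Let $m\ge1$ and $I=\{0,\dots,m\}$, and fix divisors $n_j$ of $n$ for $j\in I$. For each $v\in I$ let $a_v$ be a $\mathbb Z/n$-valued linear form on the span of the $T_w$, where $w$ runs over the orderings of $I\setminus\{v\}$. We assume:

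- **(A1)** $n_ja_v=0$ for all $j\ne v$;
- **(A2)** for each $v$, all $w$ with $a_v(T_w)\neq0$ have the same first letter;
- **(A3)** some $a_v$ is non-zero.

By (A2) and Lemma 2.2(b), a non-zero $a_v$ is non-zero on some Lie polynomial.

Let $P_j\subseteq S\cap[1,X_j]$ consist of primes congruent to $1$ modulo $n_j$, where $X_j\geq3$. Put $X=\max X_j$ and $Y=\min X_j$. For $\mathbf p\in\prod_jP_j$ define

$$f(\mathbf p):=\sum_{v\in I}\sum_wa_v(T_w)\,\mu(p_{w_1},\dots,p_{w_m};p_v)\in\mathbb Z/n.$$

In this section and the next, constants depend only on $m$ and $n$.

A *cube* is a family $(p_j,p_j')_{j\in I}\in\prod_jP_j^2$. A vertex is obtained by choosing one prime from each pair. Let $\Delta f$ be the sum of $f$ over the vertices, with one minus sign for each primed entry. The cube is *flat* if its $2m+2$ primes are distinct and the following holds: whenever $w_1,\dots,w_s,v$ are distinct and do not exhaust $I$, the residue of $\mu(p_{w_1},\dots,p_{w_s};p_v)$ modulo $n$ is the same at all vertices.

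Let $A$ be the $\mathbb Z/n$-algebra on non-commuting generators $T_j$, $j\in I$, in which $n_jT_j=0$ and every word with a repeated letter vanishes. By (A1) we may regard $a_v$ as a form on $A$, which is zero on all words other than the orderings of $I\setminus\{v\}$. Given a cube of distinct primes and $J\subseteq I$, define $\psi_J:F\to A^\times$ by

$$x_{p_j}\mapsto1+T_j,\qquad x_{p_j'}\mapsto1-T_j\qquad(j\in J),$$

all other generators being sent to $1$. This map depends only on the pairs indexed by $J$.

**Lemma 3.1.** *For a flat cube and $J\subsetneq I$ the following hold.*

(a) *The map $\psi_J$ factors through $\mathcal G_S$. It thus cuts out a field $K_J$, unramified outside the pairs indexed by $J$.*

(b) *If $v\notin J$ and $J\cup\{v\}\ne I$, then $p_v$ and $p_v'$ split completely in $K_J$.*

(c) *We have $\Delta f=\sum_v a_v\bigl(\psi_{I\setminus v}(\sigma_{p_v})-\psi_{I\setminus v}(\sigma_{p'_v})\bigr)$.*

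*Proof.* Let $p\in\{p_v,p_v'\}$. The coefficient of a non-empty word $T_w$ in $\psi_J(y_p)$ is the alternating sum of $\mu(p_{w_1},\dots,p_{w_s};p)$ over the choices of primed and unprimed $p_{w_i}$. This gives (c), once (a) is known. By flatness, the coefficient vanishes if $w$ avoids $v$ and has length less than $m$. This gives (b).

For $v\in J$, the same vanishing shows that $\psi_J(y_p)\equiv1$ modulo the ideal $(T_v)$. That ideal has square zero, so $\psi_J(y_p)$ commutes with $T_v$. Moreover $(1\pm T_v)^p=1\pm T_v$, since $n_v\mid p-1$. Now (a) follows from Lemma 2.1. □

Write a cube as $(q,q';z)$, where $(q,q')$ is the pair with index $0$ and $z=(p_j,p_j')_{1\le j\le m}$. We want to express $\Delta f$ through the Frobenius of $q$ in a field depending only on $z$. The term $v=0$ in (c) already has this form. The other terms will be converted by Artin reciprocity.

**Until the last paragraph of this section, $n$ is a power of a prime $\ell$.**

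For $v\ge1$ put $K_v:=K_{I\setminus\{0,v\}}$. This is an $\ell$-extension of bounded degree, ramified in a set $S'$ of at most $2m$ primes. The group $\mathrm{Cl}(K_v)/n$ is a quotient of a subgroup of bounded index in $\mathcal G_{S'}(\ell)$, and $\mathcal G_{S'}(\ell)$ has at most $2m$ generators. Hence $|\mathrm{Cl}(K_v)/n|=O(1)$. By Minkowski's bound we can choose a numbered list $\mathfrak B(K_v)$ of integral ideals of norm $X^{O(1)}$ representing this group. We let the list depend only on the field $K_v$.

Call $z$ *regular* if its primes are distinct, $\psi_{I\setminus0}$ factors through $\mathcal G_S$, and for every $v\ge1$:

- the primes $p_v$ and $p_v'$ split completely in $K_v$;
- the prime $p_v$ is coprime to all members of $\mathfrak B(K_v)$.

For regular $z$, let $\mathfrak p_v,\mathfrak p_v'$ be the primes of $K_v$ given by $\iota_{p_v},\iota_{p_v'}$. Choose $\alpha_v\in K_v^\times$, depending only on $z$, such that

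$$\mathfrak p_v/\mathfrak p_v'=(\alpha_v)\,\mathfrak b_v\,\mathfrak c^n\qquad\text{with }\mathfrak b_v\in\mathfrak B(K_v)\text{ and }\mathfrak c\text{ a fractional ideal}.\tag{1}$$

Let $\zeta$ be a primitive $n_0$th root of unity and $E=\mathbb Q(\zeta)$. For $\alpha\in K_v^\times$ and $\eta\in\Gamma_{K_vE}$, define $\kappa_\alpha(\eta)\in\mathbb Z/n_0$ by $\eta(\alpha^{1/n_0})=\zeta^{\kappa_\alpha(\eta)}\alpha^{1/n_0}$. The group $\mathrm{Gal}(K_v/\mathbb Q)$ acts on $A$ from the right by $u^s=\psi(s)^{-1}u\,\psi(s)$, where $\psi=\psi_{I\setminus\{0,v\}}$.

Let $\mathbf u=(u_1,\dots,u_m)$ be a tuple in the ideal $(T_0)$, with each $u_v$ equal to $T_0$ plus terms of higher degree. Put

$$\theta_v(\eta):=\sum_{s\in\mathrm{Gal}(K_v/\mathbb Q)}\kappa_{s\alpha_v}(\eta)\,a_v(u_v^s).$$

Let $N_z\le\Gamma_E$ be the subgroup fixing all the $K_v$. On $N_z$ the element $\psi_{I\setminus0}(\eta)-1$ is homogeneous of degree $m$, and hence additive in $\eta$. Therefore

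$$\Theta_{z,\mathbf u}(\eta):=e\Bigl(a_0(\psi_{I\setminus0}(\eta))-\sum_{v\ge1}\theta_v(\eta)\Bigr)$$

is a character of $N_z$. It is trivial on $\Gamma_{L_z}$, where $L_z$ is generated by $E$, $K_{I\setminus0}$ and all $(s\alpha_v)^{1/n_0}$.

The field $L_z$ is Galois of bounded degree. By (1) it is ramified only at the primes of $z$ and at divisors of $n\prod_v\mathcal N\mathfrak b_v$. So its discriminant is $X^{O(1)}$, and it has $O(\log X)$ ramified primes.

**Proposition 3.2.** *For regular $z$ there exists $\gamma_z\in N_z$ with $\Theta_{z,\mathbf u}(\gamma_z)\ne1$ which, for each $j=1,\dots,m$, lies in the normal closure of $\tau_{p_j}$ in $\Gamma_{\mathbb Q}$.*

*Proof.* Write $\tau_j=\tau_{p_j}$. Note that $\tau_v$ fixes $K_vE$.

First suppose that $a_v=0$ for all $v\ge1$. Choose $w$ with $a_0([T_w])\neq0$ and take $\gamma_z=[\tau_{w_1},\dots,\tau_{w_m}]$. This element lies in $N_z$, and $\psi_{I\setminus0}(\gamma_z)=1+[T_w]$, as required.

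Now suppose that $a_v\ne0$ for some $v\ge1$. By Lemma 2.2(b) there is an ordering $j_1,\dots,j_{m-1}$ of $I\setminus\{0,v\}$ with $a_v([T_0,T_{j_1},\dots,T_{j_{m-1}}])\ne0$. Let $\rho$ be a complex conjugation and take

$$\gamma_z=[\tau_v,\rho,\tau_{j_{m-1}},\dots,\tau_{j_1}].$$

Since $K_{I\setminus0}$ is Galois of odd degree, $\rho$ acts trivially on it. So $[\tau_v,\rho]$ and $\gamma_z$ fix $K_{I\setminus0}E$. In particular $\gamma_z\in N_z$, and the term involving $a_0$ vanishes at $\gamma_z$.

For $i\ge1$ and $\eta\in\Gamma_{K_iE}$ put

$$k_i(\eta)=\sum_s\kappa_{s\alpha_i}(\eta)\,s\in(\mathbb Z/n_0)[\mathrm{Gal}(K_i/\mathbb Q)],$$

so that $\theta_i(\eta)=a_i(u_i^{k_i(\eta)})$. Let $\epsilon$ be the cyclotomic character. For $t\in\Gamma_{\mathbb Q}$ we have $\kappa_\alpha(t^{-1}\eta t)=\epsilon(t)^{-1}\kappa_{t\alpha}(\eta)$, and so

$$k_i([\eta,t])=(\epsilon(t)^{-1}t^{-1}-1)\,k_i(\eta).$$

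It follows that

$$k_i(\gamma_z)=(\tau_{j_1}^{-1}-1)\cdots(\tau_{j_{m-1}}^{-1}-1)\,k_i([\tau_v,\rho]).$$

For $i\ne v$ this product contains the factor $\tau_i^{-1}-1=0$. Thus $\theta_i(\gamma_z)=0$.

For $i=v$, equation (1) and regularity show that $\operatorname{ord}_{\mathfrak p_v}(s\alpha_v)$ is congruent modulo $n$ to $1$ if $s=1$, and to $0$ otherwise. Hence $k_v(\tau_v)$ is a unit $\nu\in\mathbb Z/n_0$, and $k_v([\tau_v,\rho])=-2\nu$. The element $\tau_j^{-1}-1$ acts on $A$ by $u\mapsto-[u,T_j]$. The higher terms of $u_v$ lead to degree greater than $m$, where $a_v$ vanishes. We obtain

$$\theta_v(\gamma_z)=\pm2\nu\,a_v([T_0,T_{j_1},\dots,T_{j_{m-1}}]).$$

This is non-zero because $n$ is odd. □

Let $q\in P_0$. In the maximal abelian extension of $\mathbb Q_q$ of exponent $n_0$, the reciprocity map sends a unit $b$ to a power $\tau_q^{i(b)}$. There is a primitive $n_0$th root of unity $\zeta_q\in\mathbb Q_q$ with

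$$b^{(q-1)/n_0}\equiv\zeta_q^{i(b)}\pmod q\qquad\text{for all }b\in\mathbb Z_q^\times.$$

Let $t_q\in\Gamma_{\mathbb Q}$ be any element with $\iota_qt_q(\zeta)=\zeta_q$. These elements form a coset of $\Gamma_E$. Put $\tilde\tau_q=t_q^{-1}\tau_qt_q$ and $\tilde\sigma_q=t_q^{-1}\sigma_qt_q$. Then $\tilde\sigma_q\in\Gamma_E$ is a Frobenius element at a prime $\mathfrak q$ of $E$ of norm $q$, and $\mathfrak q$ depends only on $q$.

Call a flat cube *ordinary* if, for all $v\ge1$, the primes $q,q',p_v$ are coprime to all members of $\mathfrak B(K_v)$. Its part $z$ is then regular, by Lemma 3.1.

**Proposition 3.3.** *For an ordinary cube put $u_v=\psi_{I\setminus v}(\tilde\tau_q)-1$. Then $\tilde\sigma_q\in N_z$ and*

$$e(\Delta f)=\Theta_{z,\mathbf u}(\tilde\sigma_q)\;h(z,q')\;\prod_{v\ge1}e(\chi_v(\mathfrak b_v)),$$

*where $|h|=1$ and $\chi_v$ is a $\mathbb Z/n$-valued character of the ideals of $K_v$ prime to $qq'$. Neither $u_v$ nor $\chi_v$ depends on the pair $(p_v,p_v')$, and $h$ depends neither on $q$ nor on $t_q$.*

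*Proof.* The prime $q$ splits completely in $E$ and in all $K_v$, so $\tilde\sigma_q\in N_z$. The element $\psi_{I\setminus0}(\sigma_q)$ is central in the image of $\psi_{I\setminus 0}$, and thus equals $\psi_{I\setminus0}(\tilde\sigma_q)$. This accounts for the term $v=0$ in Lemma 3.1(c); its $q'$-part is absorbed in $h$.

Let $v\ge1$. The group $\mathrm{Gal}(K_{I\setminus v}/K_v)$ is a subgroup of $1+(T_0)$, which is abelian of exponent dividing $n_0$. Let $\chi_v$ be its character $1+u\mapsto a_v(u)$. For $j\neq0,v$, the inertia generators $1\pm T_j$ have the same order in the Galois groups of $K_{I\setminus v}$ and of $K_v$. So $\chi_v$ is unramified outside $qq'$.

Since $p_v$ and $p_v'$ split completely in $K_v$, the $v$th term in Lemma 3.1(c) is $\chi_v(\mathfrak p_v/\mathfrak p_v')$. By (1) and Artin reciprocity, this equals

$$\chi_v(\mathfrak b_v)-\sum_{\mathfrak Q\mid qq'}\chi_{v,\mathfrak Q}(\alpha_v),$$

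where $\chi_{v,\mathfrak Q}$ is the local component at $\mathfrak Q$. The infinite places contribute nothing, as $n$ is odd.

The primes $\mathfrak Q\mid q$ correspond to the embeddings $\iota_qt_qs$ with $s\in\mathrm{Gal}(K_v/\mathbb Q)$. The associated inertia generator is $s^{-1}\tilde\tau_qs$, and $\chi_v$ takes the value $a_v(u_v^s)$ on it. By (1), the image of $\alpha_v$ in $\mathbb Q_q$ is an $n$th power times a unit $b$. By the choice of $t_q$ we have $i(b)=\kappa_{s\alpha_v}(\tilde\sigma_q)$. So the primes above $q$ contribute exactly $\theta_v(\tilde\sigma_q)$ to the sum.

The same computation at $q'$, using $\iota_{q'}$ and the inertia generator $1-T_0$, gives an expression in $z$ and $q'$ alone. We absorb it in $h$. □

For general odd $n$, apply these constructions to each primary component of $\mathbb Z/n$, using the corresponding powers of $\zeta$ and $\zeta_q$. The words "regular" and "ordinary" then refer to all components at once. Intersect the groups $N_z$, multiply the characters, and take the composite of the fields. Condition (A3) was used only to construct $\gamma_z$, so we take $\gamma_z$ from a component where it holds. The proof that $\gamma_z\in N_z$ applies to every component. The value $\Theta_{z,\mathbf u}(\gamma_z)$ has a non-trivial primary part. Hence both propositions hold for all odd $n$, with one factor $e(\chi_v(\mathfrak b_v))$ for each component.

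## 4. A LARGE SIEVE FOR MILNOR INVARIANTS

We keep the notation of Section 3.

**Theorem 4.1.** *Assume (A1)–(A3). There exists $\delta=\delta(m,n)>0$ such that, for every weight $h$,*

$$\sum_{\mathbf p\in P_0\times\dots\times P_m}e(f(\mathbf p))\,h(\mathbf p)\ll X_0\cdots X_m\,Y^{-\delta}\log X.$$

*Proof.* The hypotheses are symmetric in the indices, so we may assume $X_0=X$. We average the $j$th variable over all integers in $[1,X_j]$, and include the conditions $p_j\in P_j$ in the weight. The average is at most $1$ in absolute value. It therefore suffices to bound some fixed power of it by $(\log X)^{O(1)}Y^{-\delta}$.

Step 1: We pass to flat cubes. The residues in the definition of flatness are colourings. After splitting into $O(1)$ sums, we may assume that they are constant on the support of $h$. Apply Lemma 2.3 to $\Phi=e(f)h$. It remains to bound

$$V=\mathbb E_{(q,q';z)}\;e(\Delta f)\,H,$$

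where $H$ is a weight in the $m+1$ pairs. Every cube of distinct primes in the support of $H$ is flat.

The tuples with a repeated entry form a proportion $O(1/Y)$. The field $K_v$ does not depend on $q$, $q'$ or $p_v$, and only $O(\log X)$ primes divide the norms of the members of $\mathfrak B(K_v)$. So the flat cubes which are not ordinary form a proportion $O(\log X/Y)$.

Step 2: We insert Proposition 3.3. Extend $\Theta_{z,\mathbf u}$ by zero outside $N_z$, and let it vanish identically if $z$ is not regular.

The element $u_v$ and the list $(\chi_v(\mathfrak b))_{\mathfrak b\in\mathfrak B(K_v)}$ are colourings independent of the $v$th pair. The position of $\mathfrak b_v$ in $\mathfrak B(K_v)$ is a colouring depending only on $z$. We give these colourings an extra value where they are undefined, and split according to their values. Up to an error $O(\log X/Y)$, we find that $|V|$ is at most the average over $q'$ of a sum of $O(1)$ terms $|V'|$, where

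$$V'=\mathbb E_q\,\mathbb E_z\;1_{P_0}(q)\,\Theta_{z,\mathbf u}(\tilde\sigma_q)\,H_0(z)\prod_{j=1}^mH_j(q,z).$$

Here $\mathbf u$ is constant, all $|H_j|\le1$, and $H_j$ is independent of the $j$th pair. This holds for every choice of the elements $t_q$. The function $H_0$ does not depend on that choice.

Step 3: We remove the weights. Apply Lemma 2.3 to the $m$ pairs in $z$ for each fixed $q$, and then Hölder's inequality in $q$. With $x=(z^0,z^1)$ we obtain

$$|V'|^{2^m}\le\mathbb E_x\,\varepsilon_x\,\mathbb E_q\,1_{P_0}(q)\,\Theta_x(\tilde\sigma_q),\qquad\Theta_x=\prod_{\omega\in\{0,1\}^m}\mathcal C^{|\omega|}\Theta_{z^\omega,\mathbf u},\tag{2}$$

where $|\varepsilon_x|\le1$ and $\varepsilon_x$ is independent of the $t_q$. Only those $x$ contribute for which all $z^\omega$ are regular. For them, $\Theta_x$ is a character of $N_x=\bigcap_\omega N_{z^\omega}$, extended by zero. Let $L_x$ be the composite of the $L_{z^\omega}$, and put $\gamma_x=\gamma_{z^0}$.

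If $\omega_j=1$, then $z^\omega$ does not involve the variable $p_j$ of $z^0$. After discarding a proportion $O(\log X/Y)$ of all $x$, we may therefore assume that this prime is unramified in $L_{z^\omega}$. By Proposition 3.2, the element $\gamma_x$ then acts trivially on $L_{z^\omega}$ for all $\omega\neq0$. Consequently

$$\gamma_x\in N_x\qquad\text{and}\qquad\Theta_x(\gamma_x)=\Theta_{z^0,\mathbf u}(\gamma_{z^0})\ne1.$$

In the same way, $\gamma_x$ acts trivially on a given $L_{x'}$ unless the prime $p_1$ of $z^0$ ramifies there. This happens for a proportion $O(\log X/Y)$ of all $x$.

Step 4: We average over the $t_q$. Give each $t_q$ the Haar measure on its coset of $\Gamma_E$. If $q$ is unramified in $L_x$, then the mean of $\Theta_x(\tilde\sigma_q)$ is $\lambda_x(\mathfrak q)/(\Gamma_E:N_x)$, in the notation of Lemma 2.4. The ramified $q$ contribute $O(\log X/X)$.

Lemma 2.4, with $R$ the number of all integer tuples $x$ and $\beta\ll\log X/Y$, bounds the mean of (2) by $(\log X)^{O(1)}Y^{-\delta}$. Since $V$ does not depend on the $t_q$, the theorem follows. □

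## 5. NILPOTENT GROUPS

Let $G\ne1$ be nilpotent of odd order, class $c$ and exponent $n$. Let $P_i\subseteq[1,X_i]$, for $1\le i\le r$, be sets of primes not dividing $n$, and take $S=\bigcup_iP_i$. As before, assume $X_i\geq 3$ and put $X=\max X_i$ and $Y=\min X_i$. We write

$$\mathcal E:=X_1\cdots X_r\,Y^{-\delta}\log X,$$

where $\delta>0$ and all implied constants depend only on $G$ and $r$. Tuples $\mathbf p\in\prod_iP_i$ are now understood to have distinct entries. This changes their number by $O(\mathcal E)$.

Fix $g_1,\dots,g_r\in G$. For a tuple $\mathbf p$, consider the homomorphism $F\to G$ which sends $x_{p_i}$ to $g_i$ and all other generators to $1$. Let $y_v(\mathbf p)\in G$ be the image of $y_{p_v}$. It is defined whether or not the homomorphism factors through $\mathcal G_S$.

**Proposition 5.1.** *Suppose that $g_i^{p-1}\in G_2$ for all $p\in P_i$. Let $H_1,\dots,H_r\le G$ be subgroups satisfying the following condition.*

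$(*)$ *For all $v$ and all $m\ge1$, the group $G_m$ is generated by $G_{m+1}$, by $H_v\cap G_m$, and by the commutators $[g_{w_1},\dots,g_{w_m}]$ with $w_1,\dots,w_m,v$ distinct.*

*Then for all $b_1,\dots,b_r\in G$,*

$$\bigl|\{\mathbf p\mid y_v(\mathbf p)\in b_vH_v\text{ for all }v\}\bigr|=\prod_{i=1}^r\frac{|P_i|}{(G:H_i)}+O(\mathcal E).$$

*Proof.* We may assume that each $P_i$ lies in one residue class modulo $n$. Put $n_i=\gcd(n,p-1)$ for $p\in P_i$, so that $g_i^{n_i}\in G_2$. Define

$$\Phi_m(\mathbf p)=\prod_v(G:H_vG_{m+1})\cdot1\bigl[y_v(\mathbf p)\in b_vH_vG_{m+1}\bigr].$$

Since $\Phi_0=1$ and $G_{c+1}=1$, it suffices to show that $\sum_{\mathbf p}(\Phi_m-\Phi_{m-1})\ll\mathcal E$ for $1\le m\le c$.

The group $Q_v=H_vG_m/H_vG_{m+1}$ is abelian and isomorphic to $G_m/(H_v\cap G_m)G_{m+1}$. By orthogonality of characters,

$$\Phi_m-\Phi_{m-1}=\sum_{\xi\ne0}\Phi_{m-1}\cdot e\Bigl(\sum_v\xi_v\bigl(b_v^{-1}y_v(\mathbf p)\bigr)\Bigr),\tag{3}$$

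where $\xi=(\xi_v)$ runs over $\prod_v\operatorname{Hom}(Q_v,\mathbb Z/n)$. Fix one $\xi\neq0$.

Step 1: We isolate the invariants involving $m+1$ primes. Let $F'$ be the analogue of $F$ on the letters $1,\dots,r$. For $y\in F'$, let $y(g)\in G$ be its value at $(g_i)$, and let $\mu_w(y)$ be its Magnus coefficients. Put

$$\Lambda_v(y)=\sum_w\xi_v([g_{w_1},\dots,g_{w_m}])\,\mu_w(y),$$

summed over the words of $m$ distinct letters other than $v$ which start with their smallest letter. Put

$$\Psi_v(y)=e\bigl(\xi_v(b_v^{-1}y(g))-\Lambda_v(y)\bigr)$$

if $y(g)\in b_vH_vG_m$, and $\Psi_v(y)=0$ otherwise.

Call a word of length at most $m$ *small* if its letters together with $v$ form a set of at most $m$ elements. We claim that $\Psi_v(y)$ depends only on the coefficients of the small words.

Suppose that $y$ and $y'$ agree on these. They then agree in all degrees below $m$, so $y^{-1}y'\in F'_m$ by Lemma 2.2(a). The Lie polynomial of $y^{-1}y'$ involves only words of $m$ distinct letters other than $v$. By Lemma 2.2(b),

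$$y'(g)\equiv y(g)\prod_w[g_{w_1},\dots,g_{w_m}]^{\mu_w(y')-\mu_w(y)}\pmod{G_{m+1}},$$

with $w$ running over the words in the definition of $\Lambda_v$. Hence $\Psi_v(y')=\Psi_v(y)$, as claimed.

The function $\Psi_v$ is locally constant on the compact group $F'$. So it depends only on the residues of the small coefficients modulo some integer, which is bounded in terms of $G$ and $r$.

Step 2: We apply Theorem 4.1. Choose $v$ with $\xi_v\ne0$. By $(*)$ and Lemma 2.2(b), some word $w$ has a non-zero coefficient in $\Lambda_v$. Let $I$ consist of $v$ and the letters of $w$, so that $|I|=m+1$. Fix the primes $p_i$ for $i\notin I$.

By Step 1, the term of (3) belonging to $\xi$ is a constant times $\prod_u\Psi_u\cdot e(\sum_u\Lambda_u)$. Here $\Psi_u$ and $\Lambda_u$ are evaluated at the image of $y_{p_u}$ in $F'$, whose coefficients are the $\mu(p_{w_1},\dots,p_{w_s};p_u)$.

Each coefficient that occurs involves a set of at most $m+1$ indices. Unless this set is $I$, it omits an element of $I$, and the residue of the coefficient is a colouring in the variables $p_i$, $i\in I$.

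The coefficients with index set $I$ occur only in the $\Lambda_u$. Together they form a function $f$ as in Section 3. It satisfies (A1) because $g_j^{n_j}\in G_2$, (A2) by the definition of $\Lambda_u$, and (A3) by the choice of $I$. Apply Theorem 4.1 and sum over the primes that were fixed. □

**Lemma 5.2.** *Suppose that $g_1,\dots,g_r$ still generate $G$ after any $m$ or fewer of them are omitted. Then, for every $v$, the group $G_m/G_{m+1}$ is generated by the $[g_{w_1},\dots,g_{w_m}]$ with $w_1,\dots,w_m,v$ distinct.*

*Proof.* Let $\xi$ be a character of $G_m/G_{m+1}$ vanishing on these commutators. The function $\xi([h_1,\dots,h_m])$ is a homomorphism in each variable. We show by descending induction on $s$ that it vanishes whenever $h_1=g_{w_1},\dots,h_s=g_{w_s}$ with $w_1,\dots,w_s,v$ distinct.

For $s=m$ this is the assumption. The step from $s$ to $s-1$ holds because the $g_i$ with $i\notin\{w_1,\dots,w_{s-1},v\}$ generate $G$. The case $s=0$ gives $\xi=0$. □

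**Theorem 5.3.** *Let $G\neq1$ be a finite nilpotent group of odd order, and let $C_1,\dots,C_r$ be conjugacy classes which generate $G$ and satisfy (I) or (II). Let $P_i\subseteq[1,X_i]$ be any set of primes admissible for $C_i$. Then*

$$\sum_{\mathbf p\in P_1\times\dots\times P_r}N(\mathbf p,\mathbf C)=|P_1|\cdots|P_r|+O\bigl(X_1\cdots X_r\,Y^{-\delta}\log X\bigr).$$

*In particular, Conjecture 1.1 holds for $\mathbf C$.*

*Proof.* Fix $(g_i)\in\prod_iC_i$. These elements generate $G$, since they generate $G/G_2$. Assume again that each $P_i$ lies in one residue class modulo $n$.

Let $H_v$ be the centralizer of $g_v$. By admissibility, the solutions $b$ of $bg_vb^{-1}=g_v^{p_v}$ form a coset $b_vH_v$. By Lemma 2.1, there is a homomorphism unramified outside $\mathbf p$ with $\tau_{p_i}\mapsto g_i$ exactly when $y_v(\mathbf p)\in b_vH_v$ for all $v$. It is then unique.

We check $(*)$. Under (I), Lemma 5.2 applies for $m<c$. For $m\ge c$ the group $G_m$ is central, and so lies in $H_v$. Under (II), the normal closure of each $g_i$ is abelian. Then a commutator with a repeated index is trivial, and a commutator involving $g_v$ lies in $H_v$.

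Proposition 5.1 now counts $\prod_i|P_i|/|C_i|+O(\mathcal E)$ tuples $\mathbf p$. Summing over the $\prod_i|C_i|$ choices of $(g_i)$ gives the formula. Conjecture 1.1 follows by the prime number theorem in progressions. □

Under a slightly stronger condition we can prescribe the completions at the ramified primes.

**Theorem 5.4.** *Let $g_1,\dots,g_r$ generate $G$ even after any $c$ or fewer of them are omitted. Let $b_i\in G$ satisfy $b_ig_ib_i^{-1}=g_i^p$ for all $p\in P_i$. Let $N'(\mathbf p)$ count the $\varphi:\Gamma_{\mathbb Q}\to G$, unramified outside $\mathbf p$, for which each pair $(\varphi(\tau_{p_i}),\varphi(\sigma_{p_i}))$ is conjugate to $(g_i,b_i)$. Then*

$$\sum_{\mathbf p}N'(\mathbf p)=\prod_{i=1}^r\frac{|P_i|}{|Z_G(g_i,b_i)|}+O(\mathcal E),$$

*where $Z_G(g_i,b_i)$ is the centralizer of the pair.*

*Proof.* By Lemma 5.2, condition $(*)$ holds with $H_v=1$, and it continues to hold when the $g_i$ are replaced by conjugates. By Proposition 5.1 and Lemma 2.1, each choice of conjugates of the $r$ pairs is realized for $|G|^{-r}\prod_i|P_i|+O(\mathcal E)$ tuples $\mathbf p$. There are $\prod_i(G:Z_G(g_i,b_i))$ such choices. □

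## 6. CHANGING THE ORDERING

A *ramification type* is a conjugacy class of non-trivial cyclic subgroups of $G$. Conditions (I) and (II) depend only on the types generated by the $C_i$.

**Corollary 6.1.** *Let $R_1,\dots,R_r$ be ramification types which generate $G$ and satisfy (I) or (II). Let $r_1,r_2,\dots$ be the multiplicities of the distinct types among them. Consider the epimorphisms $\Gamma_{\mathbb Q}\to G$ ramified at exactly $r$ primes, none dividing $|G|$, whose inertia groups have these types in some order. The number of those for which the product of the ramified primes is at most $x$ is asymptotic to*

$$\frac{r}{r_1!\,r_2!\cdots}\cdot\frac{x(\log\log x)^{r-1}}{\log x}.$$

*Proof.* Let $k_i$ be the number of conjugacy classes whose elements generate a group of type $R_i$. The group $(\mathbb Z/n)^\times$ permutes these classes transitively. So the primes admissible for any one of them have density $1/k_i$.

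Fix such classes $C_1,\dots,C_r$. By Landau's theorem on products of $r$ primes, in its form for progressions, the number of admissible $\mathbf p$ with $p_1\cdots p_r\le x$ is asymptotic to

$$\frac{r}{k_1\cdots k_r}\cdot\frac{x(\log\log x)^{r-1}}{\log x}.$$

We claim that $N(\mathbf p,\mathbf C)$ has mean $1+o(1)$ on these tuples. It is at most $|G|^r$, so we may discard a proportion $o(1)$ of them. Fix a large $B$, and discard the tuples containing a prime below $(\log x)^B$.

Cut the range of each variable into intervals of ratio $1+1/\log x$. This gives $O((\log x)^{2r})$ boxes. The boxes meeting the boundary of the region contain a proportion $o(1)$ of the tuples. On each remaining box, Theorem 5.3 has error $O(x(\log x)^{1-B\delta})$. The claim follows once $B\delta>2r+3$.

Now sum over the $k_1\cdots k_r$ choices of $\mathbf C$. Each epimorphism is counted $r_1!\,r_2!\cdots$ times. □

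Suppose that $G$ is a transitive permutation group and that the generators of all $R_i$ have the same index $i_0$, in the sense of [10]. The associated fields then have discriminant $(p_1\cdots p_r)^{i_0}$. In that case Corollary 6.1 counts these extensions by discriminant.

## 7. CONSEQUENCES AND EXAMPLES

Let $\ell$ be an odd prime. A *marked group* is a pro-$\ell$ group together with $r$ conjugacy classes that generate it. Its *reduction* is the largest quotient in which the elements of each marked class commute with one another. For $S=\{p_1,\dots,p_r\}$ we mark $\mathcal G_S(\ell)$ by the classes of the $\tau_{p_i}$.

**Corollary 7.1.** *Fix $r\ge1$ and $e_1,\dots,e_r\ge1$. Let $\mathbf p$ be uniformly distributed among the tuples of distinct primes in $[X,2X]$ with $\operatorname{ord}_\ell(p_i-1)=e_i$. Then the distribution of the reduction of $\mathcal G_S(\ell)$ converges, with error $O(X^{-\delta})$ for some $\delta>0$, to that of the reduction of*

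$$\langle x_1,\dots,x_r\mid y_ix_iy_i^{-1}=x_i^{1+\ell^{e_i}}\rangle,$$

*where the $y_i$ are independent and Haar distributed in the free pro-$\ell$ group.*

*Proof.* Both reductions are generated by $r$ abelian normal subgroups, so they have class at most $r$ by Fitting's theorem. Their abelianization is $\prod_i\mathbb Z/\ell^{e_i}$. Hence only finitely many marked groups $(G,\mathbf C)$ can occur, all of them finite. Each satisfies (II), and all our primes are admissible for it.

By Theorem 5.3, the mean number of marked homomorphisms from $\mathcal G_S(\ell)$ to $(G,\mathbf C)$ is $1+O(X^{-\delta})$. For the random presentation the mean is exactly $1$, because for $(g_i)\in\prod_iC_i$ the values $y_i(g)$ are independent and uniform in $G$.

Marked homomorphisms are surjective. So if the finitely many marked groups are ordered by size, the matrix counting marked homomorphisms between them is triangular with non-zero diagonal. Inverting it gives the claim. □

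**Example 7.2.** Condition (I) fails only if some maximal subgroup contains all but at most $c-1$ of the $C_i$. If $G$ has $k$ conjugacy classes, this excludes $O(\vartheta^rk^r)$ of the $k^r$ tuples, for some $\vartheta<1$.

Few primes may suffice. Let $G$ be an $\ell$-group with Frattini quotient $\mathbb F_\ell^d$, and assume $\ell\ge d+c-1$. For $1\le i\le d+c-1$, choose a class $C_i$ above $(1,i,\dots,i^{d-1})$. Any $d$ of these classes generate $G$, so (I) holds with $r=d+c-1$.

**Example 7.3.** In groups of class two and in groups of exponent $3$, every element commutes with its conjugates. For such groups of odd order, Conjecture 1.1 therefore holds for all $\mathbf C$.

Condition (II) also holds for the upper unitriangular group of degree $r+1$ over $\mathbb F_\ell$, with $C_i$ the class of the elementary matrix in position $(i,i+1)$. Here the class is $r$, and the number of ramified primes equals the minimal number of generators.

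**Example 7.4.** Let $G$ be dihedral of order $8$, and let $C_1,C_2$ be its two classes of non-central involutions. These satisfy (II). Take $p_1\equiv p_2\equiv1\pmod4$ and allow ramification at infinity. Then $N(\mathbf p,\mathbf C)$ equals $4$ if each prime is a square modulo the other, and $0$ otherwise. By quadratic reciprocity the two conditions coincide, so the mean is $2$. Thus Theorem 5.3 fails for groups of even order. In our argument the obstruction is the factor $2$ in the proof of Proposition 3.2.
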